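\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Full-rate lattice codes with optimal DMT\\ come from division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

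\begin{abstract}
Division algebra codes achieve the optimal diversity-multiplexing gain trade-off (DMT) with minimal delay. This paper proves the converse. With at least two receive antennas, a full lattice in $M_n(\C)$, $n\geq 3$, is DMT optimal if and only if it is equivalent to a lattice in a division algebra or in the Hermitian part of one. Every other full lattice loses at least $\kappa_n r$ in diversity at low multiplexing gains $r$, where $\kappa_n>0$ depends only on $n$.

The same holds for $n=2$ if the code is linear over an imaginary quadratic field. It also holds for real and quaternionic lattices, relative to the best DMT available in those spaces.

The proof follows the entropy of a random walk in the space of lattices, and measures its growth with an auxiliary Gaussian channel.
\end{abstract}

\section{Introduction}
In \cite{LVG}, Luzzi, Vehkalahti and Gorodnik attached three DMT curves to division algebra codes, according to whether the codewords are complex, real or quaternionic matrices. The complex curve is the optimal DMT of \cite{ZT,EKPKL}. The other two were conjectured to be exact. Vehkalahti and Luzzi \cite{VL} proved this, and showed that no real or quaternionic code does better.

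These results start from an algebra and compute a DMT. They leave open whether the algebra is needed. The non-vanishing determinant (NVD) property is sufficient for optimality, but the DMT ignores subpolynomial factors, and it depends on an average over error events rather than on the worst one. An optimal lattice could therefore have arbitrarily small determinants and no arithmetic structure.

We show that this does not happen. In each of the three spaces, a full lattice which attains the best curve at a single small multiplexing gain comes from a division algebra. All other full lattices stay away from that curve by a uniform amount. We need at least two receive antennas (one in the real case), and in $M_2(\C)$ we treat only codes that are linear over an imaginary quadratic field, such as QAM-linear codes. The precise statements are Theorems \ref{thmC}--\ref{thmH}.

The question is a relative of the Oppenheim conjecture, proved by Margulis \cite{Margulis}. Kim and Oh \cite{KO} use Ratner's theorem \cite{Ratner} to show that the determinant takes a dense set of values on a lattice in $M_n(\R)$ unless it is proportional to a rational form, and they count these values under a Diophantine condition. To affect the DMT, however, one needs many determinants that are \emph{polynomially} small. The closest result with polynomial rates is Lin's equidistribution theorem \cite{Lin}, which covers $\SL_n(\R)\times\SL_n(\R)$ along regular diagonal flows. It assumes an irreducible complement to the acting Lie algebra, together with a non-degeneracy condition. Our flow is singular for matrices of size three or more, and in the complex case our complement is reducible. We therefore give a direct proof.

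Its outline (a closing lemma, growth of dimension, and a contradiction from large dimension) is that of \cite{BFLM,LMW,Lin}. For the growth step those papers use projection theorems. We use instead the second derivative of mutual information in a Gaussian channel \cite{GSV,PP}. Averaging entropy over scales is an idea from \cite{HS}, and following a posterior covariance matrix is an idea from \cite{Eldan}.

The union bound, which was the main tool in \cite{VLL2013,LVG}, also appears here, in the opposite direction. At low multiplexing gain its leading terms overlap so little that a small error probability forces the lattice to have few nearly singular matrices.

\section{Notation and preliminaries}

\subsection{Matrix spaces and division algebras}
There are $n$ transmit and $m$ receive antennas. Codewords lie in one of the following real subspaces $V=M_\nu(\Dd)$ of $M_n(\C)$.
\begin{center}
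\begin{tabular}{c|cccc|c}
$V$ & $\Dd$ & $\beta=\dim_\R\Dd$ & $\nu$ & $\mu$ & $F$\\ \hline
$M_n(\C)$ & $\C$ & $2$ & $n$ & $m$ & imaginary quadratic\\
$M_n(\R)$ & $\R$ & $1$ & $n$ & $2m$ & $\Q$\\
$M_{n/2}(\Hh)$ & $\Hh$ & $4$ & $n/2$ & $m$ & $\Q$
\end{tabular}
\end{center}
We assume $\nu,\mu\geq2$ throughout, and put $N=\dim_\R V=\beta\nu^2$. We write $\det$ for the complex $n\times n$ determinant and $\varsigma(X)$ for the least singular value of $X$. A lattice $L\subset V$ is \emph{full} if its rank is $N$.

A full lattice is of \emph{division algebra type} if $\Q L=\psi(\mathcal J)X_0$ for an invertible $X_0\in L$. Here $F$ is a field as in the table, $\psi:\D\to M_n(\C)$ is an $F$-algebra embedding of a division algebra of degree $n$, and one of the following holds:
\begin{enumerate}
\item[(a)] the center of $\D$ is $F$, and $\mathcal J=\D$;
\item[(b)] the center of $\D$ is a quadratic extension of $F$, and $\mathcal J$ is the fixed space of an $F$-linear involution of $\D$ which is nontrivial on the center.
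\end{enumerate}
The codes of \cite{EKPKL,LVG} are of type (a). We call $L$ \emph{rational} if, for some $F$ as in the table, $\Q L$ is an $F$-vector space on which a nonzero multiple of $\det$ takes values in $F$. The next lemma is a version of the classical description of the forms of a matrix Jordan algebra \cite{KMRT}. A proof is given in the Appendix.

\begin{lemma}\label{algebra}
A full lattice is of division algebra type if and only if it is rational and contains no nonzero singular matrix. It then has the NVD property $\inf_{X\in L\setminus\{0\}}|\det X|>0$.
\end{lemma}

\subsection{System model}
The channel is $Y=\sqrt{\rho/n}\,H\bar X+W$. The matrices $H,W\in M_{m,n}(\C)$ have independent $\mathcal N_\C(0,1)$ entries, and the receiver knows $H$. Let $L(M)$ be the set of points of $L$ of Frobenius norm at most $M$. At multiplexing gain $r$ we use the code
\[
\mathcal C(\rho)=M^{-1}L(M),\qquad M=\rho^{rn/N}.
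\]
If $P_e$ is its average maximum likelihood error probability, we set
\[
d_L(r)=\liminf_{\rho\to\infty}\frac{-\log P_e}{\log\rho}.
\]
Let $d^*$ be the piecewise linear curve through $(r,(n-r)(m-r))$, $r\in\Z$. Let $d_1$ and $d_2$ be the curves through $(r,(n-2r)(m-r))$ for $2r\in\Z$ and for $r\in\Z$ respectively. Each curve ends at its first zero. We write $d_V=d^*,d_1,d_2$ in the complex, real and quaternionic cases. By \cite{ZT,EKPKL,VL}, every full lattice in $V$ has $d_L\leq d_V$, with equality if it has the NVD property. For $r\leq1/2$ all three curves satisfy
\begin{equation}\label{first}
\rho^{-d_V(r)}=\rho^{-\beta\mu\nu/2}M^{\beta\nu(\nu+\mu-1)}.
\end{equation}
A complex row of length $n$ is a pair of real rows, or a quaternionic row of length $n/2$. We may therefore regard $H$ as a Gaussian $\mu\times\nu$ matrix over $\Dd$.

The positive constants $C,c$, and those in $O(\cdot)$, depend only on $n$. The constants in $\lesssim$ and $\gtrsim$ may also depend on $L$, $m$, $r$ and on a parameter $\eps$ introduced below.

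\section{A lower bound on the error probability}
Fix $0<r\leq1/(2n)$, so that $M^N\leq\rho^{1/2}$. Suppose that the code is nearly optimal, in the sense that for some $0<\kappa<1$
\begin{equation}\label{hyp}
P_e\leq\rho^{-d_V(r)}M^\kappa\quad\text{for all large }\rho.
\end{equation}

\begin{lemma}\label{count}
Under (\ref{hyp}), $L$ contains no nonzero singular matrix. Moreover, for large $M$ and $M^{-1}\leq\delta\leq1$,
\[
\#\{X\in L(M/4)\setminus\{0\}:\ \varsigma(X)\leq\delta M^{1-\nu}\}\lesssim\delta^{2\beta}M^{\beta\nu(\nu-1)+\kappa}.
\]
\end{lemma}

\begin{IEEEproof}
A fixed proportion of the codewords come from $L(M/2)$, and the sum of two points of $L(M/2)$ lies in $L(M)$. Hence
\begin{equation}\label{pair}
P_e\gtrsim\Pp\{\norm{HX}\leq2\mu M\rho^{-1/2}\text{ for some }X\in L(M/2)\setminus\{0\}\}.
\end{equation}
A fixed singular $X\neq0$ would give $P_e\gtrsim(M\rho^{-1/2})^{\beta\mu(\nu-1)}$. Since $\rho^{1/2}\geq M^{\nu^2}$ and $\mu\geq2$, this exceeds (\ref{first}) by a factor at least $M$, contrary to (\ref{hyp}).

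Let $\mathcal E(\eta)$ be the set of unit rows $h\in\Dd^\nu$ with $|hX|\leq\eta M^{1-\nu}$ for some nonzero $X\in L(M/2)$. Assume $M^{-\nu}\lesssim\eta\lesssim1$, so that $\theta=\rho^{-1/2}M^\nu/\eta\lesssim1$. Require the first row $H_1$ of $H$ to have length in $[\theta/2,\theta]$ and direction in $\mathcal E(\eta)$. Require each other row to lie within $\rho^{-1/2}$ of $\{qH_1:q\in\Dd,\ |q|\leq1\}$. Then the event in (\ref{pair}) occurs, so
\[
P_e\gtrsim\Pp(\mathcal E(\eta))\,\theta^{\beta\nu}\big(\theta^\beta\rho^{-\beta(\nu-1)/2}\big)^{\mu-1}
=\Pp(\mathcal E(\eta))\,\rho^{-d_V(r)}\eta^{-\beta(\nu+\mu-1)}.
\]
As $\mu\geq2$, we obtain $\Pp(\mathcal E(\eta))\lesssim M^\kappa\eta^{\beta(\nu+1)}$.

Let $Q(h)$ count the nonzero $X\in L(M/4)$ with $|hX|\leq2\delta M^{1-\nu}$. These points lie within bounded distance of a subspace of codimension $\beta\nu$, so $Q(h)\lesssim M^{\beta\nu(\nu-1)}$. If $Q(h)\geq q\geq1$, apply the pigeonhole principle to their images $hX$ and to $0$. It shows that $h\in\mathcal E(\eta)$ with $\eta=C\delta q^{-1/(\beta\nu)}\gtrsim M^{-\nu}$. Therefore
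\[
\Ee\,Q(h)\lesssim M^\kappa\delta^{\beta(\nu+1)}\sum_{q\geq1}q^{-1-1/\nu}\lesssim M^\kappa\delta^{\beta(\nu+1)}.
\]
A matrix counted in the lemma contributes to $Q(h)$ whenever $h$ is within $\delta M^{-\nu}$ of the $\Dd$-line of its least singular direction. This has probability $\gtrsim(\delta M^{-\nu})^{\beta(\nu-1)}$, and the bound follows.
\end{IEEEproof}

The singular matrices have real codimension $\beta$, so a volume estimate would give $\delta^\beta$ in place of $\delta^{2\beta}$. The rest of the paper shows that only a rational lattice can have this deficit.

\section{DMT bounds for arbitrary full lattices}
For each $n\geq2$ there is a constant $\kappa_n>0$ for which the following three statements hold.

\begin{thm}{\emph{Case $V=M_n(\C)$.}}\label{thmC}
Let $m\geq2$ and let $L$ be a full lattice. If $n=2$, assume that $\Q L$ is a vector space over an imaginary quadratic field. If $L$ is of division algebra type, then $d_L=d^*$. Otherwise
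\[
d_L(r)\leq d^*(r)-\kappa_nr\qquad\text{for all }0<r\leq1/(2n).
\]
\end{thm}

\begin{thm}{\emph{Case $V=M_n(\R)$.}}\label{thmR}
Let $m\geq1$ and let $L$ be a full lattice. If $L$ is of division algebra type, then $d_L=d_1$. Otherwise $d_L(r)\leq d_1(r)-\kappa_nr$ for all $0<r\leq1/(2n)$.
\end{thm}

\begin{thm}{\emph{Case $V=M_{n/2}(\Hh)$.}}\label{thmH}
Let $n\geq4$ be even, let $m\geq2$, and let $L$ be a full lattice. If $L$ is of division algebra type, then $d_L=d_2$. Otherwise $d_L(r)\leq d_2(r)-\kappa_nr$ for all $0<r\leq1/(2n)$.
\end{thm}

\begin{remark}
For the lattices of Theorem \ref{thmC}, DMT optimality, approximate universality \cite{TV} and NVD are therefore equivalent. As an application, take the usual full-rate construction from a cyclic extension of an imaginary quadratic field $F$ and a parameter $\gamma\neq0$. The space $\Q L$ contains $F\cdot I$ and a matrix of determinant $\pm\gamma$, so $L$ is rational only if $\gamma\in F$. The fully diverse codes obtained from a transcendental $\gamma$ \cite{SRS}, or from an algebraic $\gamma\notin F$ \cite{PU}, are thus never DMT optimal when $m\geq2$.
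\end{remark}

\begin{remark}
We do not know whether the extra assumption for $n=2$ in Theorem \ref{thmC} can be removed. Without it the space $E_2$ below is reducible, and our proof does not apply. We have not tried to estimate $\kappa_n$.
\end{remark}

We first describe the groups involved. Let $S$ consist of the maps $X\mapsto f_1Xf_2^*$ with $f_1,f_2\in\SL_\nu(\Dd)$, where $*$ is the conjugate transpose. In the complex case we allow $|\det f_i|=1$. We represent elements of $S$ by pairs $(f_1,f_2)$. Let $S'$ be the commutator subgroup and $K$ the subgroup of unitary pairs. Let $a_t$ be the pair with
\[
f_1=f_2=\diag(e^{(\nu-1)t},e^{-t},\dots,e^{-t}).
\]
Put $G=\SL_\R(V)$, except that for $V=M_2(\C)$ we take the complex linear maps whose determinant has modulus one. In every case the orbit $\X=G\cdot L$ is an arithmetic quotient of finite volume. The Frobenius norm on the Lie algebra $\mathfrak g$ defines a right-invariant metric on $G$, and hence a metric on $\X$.

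Write $\mathfrak g=\mathfrak s\oplus E$ orthogonally, where $\mathfrak s$ is the Lie algebra of $S$. The adjoint action of $g\in S$ on $\xi\in E$ is written $g\xi$.

\begin{ex}{\emph{Cases $M_n(\R)$, $M_{n/2}(\Hh)$ and $M_2(\C)$.}}
Here $E=E_1=\mathfrak{sl}_\nu(\Dd)\otimes\mathfrak{sl}_\nu(\Dd)$, the tensor product being over the center of $\Dd$. This is an irreducible real representation of $S'$.
\end{ex}

\begin{ex}{\emph{Case $M_n(\C)$, $n\geq3$.}}
Here $E=E_1\oplus E_2$, where $E_1$ is as above and $E_2$ consists of the antilinear maps. Each is irreducible over $\C$ and not isomorphic to its conjugate, hence irreducible over $\R$. (For $E_2$ this uses that the standard representation of $\SL_n$ is not self-dual.) Their dimensions $2(n^2-1)^2$ and $2n^4$ are different.
\end{ex}

Let $N_0=\dim\mathfrak s$ and $N_i=\dim E_i$, and let $\Pi_i$ be the projection onto $E_i$. The eigenvalues of $\Ad(a_t)$ are $e^{j\nu t}$ with $|j|\leq2$. Put $\lambda=2\nu$. Both extremes $e^{\pm\lambda t}$ occur in each $E_i$. The $e^{\lambda t}$-eigenspace $E_i^+\subset E_i$ consists of maps
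\[
X\longmapsto\ell(X')\,e_{11},
\]
where $X'$ is the lower right block of size $\nu-1$ and $e_{11}$ is a matrix unit. The function $\ell$ runs over all real linear maps to $\Dd$. In the complex case it runs over the linear maps for $i=1$ and the antilinear maps for $i=2$. The product of two elements of $E_i^+$ is zero.

We use two standard estimates for a Haar random $k\in K$. In Cayley coordinates, a matrix coefficient $f$ of a fixed representation is a polynomial of bounded degree divided by a fixed positive polynomial. The Remez inequality then gives
\begin{equation}\label{remez}
\Pp\{|f(k)|\leq\eta\max|f|\}\leq C\eta^c\qquad(f\not\equiv0),
\end{equation}
and the same estimate holds relative to every coordinate ball. Call a lattice \emph{$\eta$-thick} if it has no nonzero vector shorter than $\eta$. Uniformly in $g\in S$,
\begin{equation}\label{nondiv}
\Pp\{gkL\text{ is not $\eta$-thick}\}\lesssim\eta^c.
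\end{equation}
This is \cite[Theorem 5.2]{KM}. Its hypotheses are that the covolumes of the sublattices of $gkL$ satisfy the local form of (\ref{remez}), and that their maxima over $k$ are bounded below. For the second, write $g^Tg=\exp P$ with $P\in\mathfrak s$ symmetric. In each exterior power $\exp P\geq1+P$, and the $K$-conjugates of $P$ average to zero. So $\Ee\norm{gky}^2\geq\norm{y}^2$ for every multivector $y$.

Fix a small neighborhood $B\subset S$ of the identity, namely the exponential of a small cube. The proof rests on three lemmas, which are proved in the Appendix. The first says that the orbit of an irrational lattice spreads out transversally to $S$.

\begin{lemma}\label{closing}
There are $c_0>0$ and an integer $D\geq1$, depending only on $n$, with the following property. If $L$ is not rational, then for infinitely many positive integers $t$ and all $z\in\X$,
\[
\Pp\{k:\ \dist(ba_tkL,z)\leq e^{-Dt}\text{ for some }b\in B\}\leq e^{-c_0t}.
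\]
\end{lemma}

Let $\eps>0$ be small in terms of $n$, with $1/\eps\in\Z$, and let $t\to\infty$. Terms $o(\cdot)$ refer to this limit, with everything else fixed. Put
\[
w=\eps t,\quad u=\eps^2t,\quad v=\eps^3t,\quad J=\eps^{-4},\quad R=e^{\sqrt t},\quad I=[5\lambda w,\,2Dt].
\]
From now on \emph{thick} means $1/R$-thick. A thick lattice has a basis of vectors of length at most $R^C$. Its covering radius is therefore at most $R^C$, and the injectivity radius of $\X$ at that point is at least $R^{-C}$. With independent uniform $b_j\in B$ and $k_j\in K$, define
\[
g_0=b_0a_tk_0,\qquad g_j=b_ja_wk_jg_{j-1},\qquad x_j=g_jL\qquad(j\leq J).
\]

For a random vector $\xi\in E$, let $\Ent_\sigma(\xi)$ be the entropy of the grid cube of side $e^{-\sigma}$ that contains it. The grid is adapted to the spaces $E_i$. Put $A_i=\Pi_i+e^u(1-\Pi_i)$, which commutes with $S$. Write $\Ee_\sigma$ for the average over $\sigma\in I$, and define the entropy gain
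\[
\Delta_i(\xi)=\Ee_\sigma\Ee_k\big[\Ent_\sigma(a_wkA_i\xi)-\Ent_\sigma(A_i\xi)\big].
\]
We call $\xi$ \emph{regular} if, for each $\sigma\in I$, the number of cubes of positive probability times the largest such probability is at most $e^u$. We call $\xi$ \emph{porous} if
\begin{equation}\label{porous}
\Ent_{\sigma+u}(\xi)-\Ent_\sigma(A_i\xi)\leq(N_i-1/8)u\qquad\text{for all $i$ and all }\sigma\in I\cap u\Z.
\end{equation}
The second lemma says that a nearly optimal code produces porous distributions. The third says that a porous distribution either gains entropy or has very little.

\begin{lemma}\label{holes}
Assume (\ref{hyp}), with $\kappa$ small enough in terms of $n$ and $\eps$. There is a set $\mathcal G\subset\X$ such that $\Pp\{x_j\in\mathcal G\}=1-o(1)$ for all $j\leq J$, and such that the following holds for large $t$. For every $y\in\X$, every random vector with values in
\[
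\{\xi\in E:\ |\xi|\leq e^{-w},\ h\exp(\xi)y\in\mathcal G\text{ for some $h\in S$ with }\norm{h-1}\leq e^{-w}\}
\]
is porous.
\end{lemma}

\begin{lemma}\label{growth}
Let $\xi$ be a random vector in the unit ball of $E$. Then $\Delta_i(\xi)\geq-C$ for each $i$. If $\xi$ is regular and porous and $t$ is large, then
\[
\Ent_{2Dt}(\xi)\leq C\eta^{1/16}t,\qquad\text{where }\eta=\eps+v^{-1}\sum_i\max(\Delta_i(\xi),0).
\]
\end{lemma}

\begin{IEEEproof}[Proof of Theorems \ref{thmC}, \ref{thmR} and \ref{thmH}]
A lattice of division algebra type has NVD by Lemma \ref{algebra}, so $d_L=d_V$. Suppose that $L$ is not of this type. We show that (\ref{hyp}) fails for the $\kappa$ of Lemma \ref{holes}, once $\eps$ is small enough in terms of $n$. Since $M\geq\rho^{r/(2n)}$, this gives the theorems with $\kappa_n=\kappa/(2n)$.

Assume (\ref{hyp}). By Lemmas \ref{count} and \ref{algebra}, $L$ is not rational. Let $t\to\infty$ through the integers of Lemma \ref{closing}.

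\paragraph{Local coordinates}
For each $i$, give $\X$ the metric induced by the norm $(|\zeta|^2+|A_i\xi|^2)^{1/2}$ on $\mathfrak s\oplus E$. At radii below $e^{-w}$ it is doubling with constant $O(1)$, because $w\gg u$. Let $\Ent^i_\sigma(x)$ be the entropy of a random lattice $x$ for the Voronoi partition of a maximal $e^{-\lfloor\sigma\rfloor}$-separated set in this metric.

Partition $\X$ in the same way, using the original metric and the radius $\varrho=e^{-3\lambda w}$. Let $\omega$ be the cell containing $x_j$. By (\ref{nondiv}), cells without a thick lattice have total probability $\lesssim R^{-c}$. The logarithm of the number of atoms that the walk can reach is $\lesssim t$ in all our partitions. These cells therefore contribute $o(1)$ to every entropy, and we disregard them. Finiteness of the volume gives
\begin{equation}\label{trivial}
\Ent(\omega)\leq Cw,\qquad\Ent^i_\sigma(x_j)\leq Ct\quad(\sigma\in I).
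\end{equation}

Choose a thick lattice $y_\omega$ in each remaining cell. We can write uniquely $x_j=\exp(\zeta)\exp(\xi)y_\omega$, with $\zeta\in\mathfrak s$ and $\xi\in E$ of size $O(\varrho)$. We claim that for $\sigma\in I$, and for $g=1$ or any fixed $g=a_wk$,
\begin{equation}\label{chart}
\Ent^i_\sigma(gx_j)=\Ent(\omega)+N_0(\sigma-3\lambda w)+\Ent_\sigma(gA_i\xi\mid\omega)+o(t).
\end{equation}
The preimage under $g$ of a ball of radius $e^{-\sigma}$ has diameter $O(e^{-\sigma+\lambda w})$, so it meets $O(1)$ cells. This accounts for the term $\Ent(\omega)$.

Two points of one cell differ by the exponential of their coordinate difference, up to relative error $O(\varrho)$. After we apply $g$ and $A_i$, the relative error is $O(\varrho e^{2\lambda w+u})=o(1)$. The image of the cell has diameter $O(\varrho e^{\lambda w+u})$. This is much less than $e^{-\lambda w}R^{-C}$, a lower bound for the injectivity radius at $gy_\omega$. Thus $(\Ad(g)\zeta,gA_i\xi)$ is a uniformly bi-Lipschitz chart on the image.

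It remains to find the entropy of the cube of $\Ad(g)\zeta$, given $\omega$ and the cube of $gA_i\xi$. It is at most $N_0(\sigma-3\lambda w)+O(1)$, because $\Ad(g)$ preserves volume on $\mathfrak s$. For the lower bound, divide $B$ into cubes of side comparable to $\varrho$. Condition on $b_j^{-1}x_j$ and on the cube containing $b_j$. Then $b_j$ is uniform in that cube, $\omega$ has $O(1)$ possible values, and $\omega$ determines $\xi$. Each joint value of $\omega$ and the cube of $\Ad(g)\zeta$ has probability $O((e^{-\sigma}/\varrho)^{N_0})$. This proves (\ref{chart}).

\paragraph{A step with small gain}
Put $\mathcal H^i_j=\Ee_\sigma[\Ent^i_\sigma(x_j)-N_0\sigma]$. Entropy is concave, and the elements of $B$ are uniformly bi-Lipschitz for our metrics. Hence (\ref{chart}) and Lemma \ref{growth} give
\begin{equation}\label{mono}
\mathcal H^i_{j+1}-\mathcal H^i_j\geq\Delta_i(\xi\mid\omega)-o(t)\geq-o(t),
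\end{equation}
where $\Delta_i(\xi\mid\omega)$ is the average gain of the conditional laws of $\xi$.

For a thick $z$ and any $y$, we have $\Pp\{\dist(b_0y,z)\leq Ce^{-\sigma}\}\leq R^Ce^{-N_0\sigma}$. To see this, cut $B$ into $R^C$ pieces smaller than the injectivity radius at $z$. Thus $\Ent^i_\sigma(x_0)\geq N_0\sigma-o(t)$. For $\sigma\geq Dt+C$, Lemma \ref{closing} improves this by $c_0t$. With (\ref{trivial}) and (\ref{mono}) we obtain
\[
c_0t/2-o(t)\leq\mathcal H^i_j\leq Ct\qquad(0\leq j\leq J).
\]
Sum (\ref{mono}) over $i$ and $j$, and use (\ref{chart}) with $g=1$. We find a step $j<J$ at which
\begin{equation}\label{step}
\sum_i\Delta_i(\xi\mid\omega)\leq Ct/J=C\eps v,\qquad
\Ent_{2Dt}(\xi\mid\omega)\geq c_0t/2-Cw.
\end{equation}

\paragraph{Conclusion}
At this step, define a label $\chi$ as follows. It records whether $x_j\in\mathcal G$. For each $\sigma\in I\cap v\Z$, it also records the integer part of $v^{-1}\log p_\sigma$, where $p_\sigma$ is the probability, given $\omega$, of the cube of side $e^{-\sigma}$ containing $\xi$. All outcomes with some $p_\sigma<e^{-Ct}$ receive one exceptional label. For a suitable $C$ this label has probability $o(1)$.

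The number of labels is bounded in terms of $n$ and $\eps$, so conditioning on $\chi$ changes every entropy by $o(t)$. With probability $1-o(1)$, the label is not exceptional, has probability at least $1/t$ given $\omega$, and says that $x_j\in\mathcal G$. The law of $\xi$ given $(\omega,\chi)$ is then regular, since $Cv\leq u$. It is porous by Lemma \ref{holes}.

By (\ref{step}) and the bound $\Delta_i\geq-C$, the mean of $\eta$ over these conditional laws is $O(\eps)$. Lemma \ref{growth} and Jensen's inequality now give
\[
\Ent_{2Dt}(\xi\mid\omega)\leq C\eps^{1/16}t+o(t).
\]
For $\eps$ small in terms of $n$, this contradicts (\ref{step}).
\end{IEEEproof}

\appendix

\subsection{Proof of Lemma \ref{algebra}}
In cases (a) and (b), $\det\circ\psi$ is the reduced norm, which maps $\mathcal J\setminus\{0\}$ to $F\setminus\{0\}$. Its values on a lattice have bounded denominators, and the ring of integers of $F$ is discrete. This proves rationality and NVD.

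Conversely, let $L$ be rational with no nonzero singular matrix. Take $0\neq X_0\in L$ and put $\mathcal J=\Q LX_0^{-1}$. Then $\mathcal J\otimes_F\C=M_n(\C)$, the identity lies in $\mathcal J$, and $\det\mathcal J\subset F$. Characteristic polynomials of elements of $\mathcal J$ thus have coefficients in $F$. By polarization, $\tr(XY)$ and $\tr(X^2Y)$ lie in $F$ for $X,Y\in\mathcal J$. The trace form is nondegenerate, so $X^2\in\mathcal J$.

It follows that each $\alpha\in\mathrm{Aut}(\C/F)$ acts on $\mathcal J\otimes_F\C$ as a Jordan ring automorphism. Such a map is an automorphism or an anti-automorphism of the ring $M_n(\C)$ \cite{Herstein}.

Let $\mathcal B\subset M_n(\C)\times M_n(\C)^{\mathrm{op}}$ be the $F$-algebra generated by the pairs $(X,X)$, $X\in\mathcal J$. Its complex span contains the diagonal and all $(XY-YX,0)$, so it is the whole product. For each $\alpha$, one of the maps $(X,Y)\mapsto(\alpha X,\alpha Y)$ and $(X,Y)\mapsto(\alpha Y,\alpha X)$ is a semilinear automorphism fixing $\mathcal B$ pointwise. Hence $\mathcal B$ is an $F$-form of the product. Exchanging the factors gives an involution of $\mathcal B$ which is nontrivial on the center and has fixed space $\mathcal J$.

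If the center is $F\times F$, then $\mathcal B=\D\times\D^{\mathrm{op}}$ and the first projection identifies $\mathcal J$ with $\D$. This is case (a). Otherwise $\mathcal B$ is a matrix algebra over a division algebra, and the involution is adjoint to a Hermitian form \cite{KMRT}. If the matrix size exceeded one, diagonalizing this form would give a nonzero singular idempotent in $\mathcal J$. So we are in case (b). \hspace*{\fill}~\IEEEQED

\subsection{Proof of Lemma \ref{closing}}
In this proof the constants $C$ do not depend on $D$, which is chosen last. Suppose that for every large integer $t$ there is a $z$ for which the set $\Omega\subset K$ in the statement has measure greater than $e^{-c_0t}$. We show that $L$ is rational.

For $k\in\Omega$ write $z=q_kL$, where $q_k=(1+O(e^{-Dt}))p_k$ and $p_k=b_ka_tk$. Fix $k_*\in\Omega$. Then $\gamma_k=q_{k_*}^{-1}q_k$ preserves $L$, has norm at most $e^{Ct}$, and lies within $e^{-(D-C)t}$ of $p_{k_*}^{-1}p_k\in S$.

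\setcounter{paragraph}{0}
\paragraph{A general claim}
Let $\mathcal O$ be $\Z$ or the ring of integers of an imaginary quadratic field. Let $\mathcal P$ be one of the real or complex representations listed at the end of the proof. Each has a basis in which the $\gamma_k$ have entries in $\mathcal O$, up to a fixed denominator. Its $S'$-fixed vectors form a line spanned by a vector $\phi$, and $\norm{\gamma_k\phi-\phi}\leq e^{-(D-C)t}$. We claim that a nonzero multiple of $\phi$ has coordinates in $\mathcal O$.

Let $\mathcal R$ be the $S$-invariant complement of that line. For $0\neq y\in\mathcal R$,
\begin{equation}\label{expand}
\Pp\{\norm{a_{\pm t}ky}\leq e^{t/2}\norm{y}\}\leq Ce^{-2c_0t},
\end{equation}
with a suitable $c_0$. Indeed, $a_t$ has determinant one and is nontrivial in both factors of $S'$. It therefore has positive integer weights in every nonzero subrepresentation of $\mathcal R$. If $Ky$ lay in the sum of the nonpositive weight spaces, so would $Sy$, because every element of $S$ is a lower triangular pair times an element of $K$. By compactness, the positive weight part of $ky$ has maximum norm at least $c\norm y$. Now apply (\ref{remez}). The case of $a_{-t}$ is symmetric.

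Consider the linear equations $(\gamma_k-1)y=0$, $k\in\Omega$, with denominators cleared. They almost annihilate $\phi$, so their minors of size $\dim\mathcal P$ have modulus less than one and vanish. Cramer's rule gives a solution $y_t\neq0$ with coordinates in $\mathcal O$ and norm at most $e^{Ct}$. Let $y'$ be its component in $\mathcal R$. We show that $\norm{y'}\leq e^{-Dt/2}$.

Suppose not. The vector $q_ky_t$ does not depend on $k\in\Omega$. Its component $f$ in $\mathcal R$ satisfies $\norm{p_ky'-f}\leq e^{-(D-C)t}$. By (\ref{expand}), some $k\in\Omega$ expands $y'$, so $\norm f\geq\norm{y'}$. Consequently $\norm{p_k^{-1}f}\leq2\norm f$ for every $k\in\Omega$. By the Iwasawa decomposition, $p_k^{-1}=b'a_{-t}k'$ with $k'\in K$ and $b'$ bounded.

For any fixed $C'\geq2$ and either sign, the set of $k\in K$ for which $a_{\pm t}ka_{\mp t}$ has operator norm at most $C'$ has measure comparable to $\theta=e^{-2\beta\nu(\nu-1)t}$. This is because the condition says that the off-diagonal entries in the first row of both components are $O(e^{-\nu t})$.

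Let $Q$ be the number of distinct elements $q_k$. If $q_k=q_l$, then $a_tkl^{-1}a_{-t}$ is bounded. Thus $\Pp(\Omega)\lesssim Q\theta$.

Next choose one $k$ for each of these $Q$ elements, and consider the set of $k''k'$ with $\norm{a_{-t}k''a_t}\leq2$. Every $l$ in this set satisfies $\norm{a_{-t}lf}\leq C\norm f$. If the sets belonging to $k$ and $\tilde k$ meet, then $p_k^{-1}p_{\tilde k}$ is bounded. Hence so is the automorphism $q_k^{-1}q_{\tilde k}$ of $L$, and the sets have bounded overlap. By (\ref{expand}), $Q\theta\lesssim e^{-2c_0t}$. This contradicts $\Pp(\Omega)>e^{-c_0t}$.

Thus $y_t$ is within $e^{-Dt/2}$ of the line of $\phi$. The $2\times2$ minors of $(y_t,y_{t+1})$ are then less than one in modulus, and vanish. All $y_t$ with $t$ large span the same line, which must be that of $\phi$. The claim follows.

\paragraph{Application}
In the real and quaternionic cases, take for $\mathcal P$ the real forms of degree $n$ on $V$, with $\phi=\det$. The claim says that $L$ is rational.

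In the complex case, first take $\mathcal P=\mathfrak{sl}_\R(V)$, with $\phi$ equal to multiplication by $\sqrt{-1}$. The claim shows that $\Q L$ is a vector space over an imaginary quadratic field $F$. The $\gamma_k$ almost commute with $F$, so by integrality they commute with it. Their complex determinants are then units of $F$, and have twelfth power one.

If $p\in S$ multiplies $\det X$ by $\chi$, its complex determinant on $V$ is $\chi^n$. The $\gamma_k$ therefore fix $\det^{12n}$ up to $e^{-(D-C)t}$. Apply the claim to the complex forms of degree $12n^2$, written in an $F$-basis of $\Q L$. It shows that a multiple of $\det^{12n}$ is defined over $F$. By unique factorization, so is a multiple of $\det$. \hspace*{\fill}~\IEEEQED

\subsection{Proof of Lemma \ref{holes}}
Norms of $\nu\times\nu$ matrices are operator norms in this proof. Put $\delta=e^{-u/100}$ and $P_0=\diag(0,1,\dots,1)$. Choose $R_1=R^C$ so that $1/(2R)$-thick lattices have covering radius at most $R_1/R$. For $l=1,2$, let $\mathcal S_l$ be the set of lattices containing a matrix $Z$ with
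\[
\norm{Z/R_1-P_0}\leq lR^{-1/2},\qquad\varsigma(Z)\leq l\delta.
\]
Let $K_l$ consist of the unitary pairs with both components within $l/8$ of the identity. Define $\mathcal G$ as the set of $x\in\X$ such that, for every $\tau=(\sigma+u/4)/\lambda$ with $\sigma\in I\cap u\Z$,
\begin{equation}\label{good}
\Pp\{a_\tau kx\text{ is not thick}\}\leq1/t,\qquad
\Pp\{k\in K_2,\ a_\tau kx\in\mathcal S_2\}\leq\delta^{3\beta/2}.
\end{equation}
The number of these $\tau$ is bounded independently of $t$, and $w\leq\tau\leq Dt$.

\setcounter{paragraph}{0}
\paragraph{The walk stays in $\mathcal G$}
By (\ref{nondiv}) and Markov's inequality, $x_j$ satisfies the first condition with probability $1-o(1)$.

For the second, put $T=t+jw+\tau$ and $a_\tau kg_j=(f_1,f_2)$. We always have $\norm{f_i^{-1}}\lesssim e^T$. A random unitary matrix times a fixed matrix $f$ has first row of length at least $\norm f/t$, with probability $1-o(1)$. Apply this at each step of the walk. We obtain an event of probability $1-o(1)$, not involving $k_0$, on which the following holds for all $k\in K_2$:
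\[
\norm{f_i}=e^{(\nu-1)T+o(t)},\qquad\text{and the first row of $f_i$ has length at least }\norm{f_i}/2.
\]

On this event, suppose that $Z=f_1Xf_2^*$, with $X\in L$, is as in the definition of $\mathcal S_2$. By Lemma \ref{count}, $X$ is invertible. We have $Z^{-1}/\norm{Z^{-1}}=qe_{11}+o(1)$ with $|q|=1$, and $X^{-1}=f_2^*Z^{-1}f_1$. Hence
\[
\norm X\leq e^{2T+o(t)},\qquad\varsigma(X)\leq\varsigma(Z)e^{-2(\nu-1)T+o(t)}.
\]
The singular values of $X$ and $Z$ have the same product, so the other $\nu-1$ singular values of $X$ are $e^{2T+o(t)}$. By Lemma \ref{count}, the number of $X\in L$ with these properties is at most
\[
\delta^{2\beta}e^{2\beta\nu(\nu-1)T+2\kappa T+o(t)}.
\]

Fix such an $X$ and condition on everything except $k_0$. The directions $h_1,h_2$ of the first rows of $f_1,f_2$ are independent and uniform. The bound $\norm Z\leq2R_1$ forces $|h_1X|,|Xh_2^*|\leq e^{(2-\nu)T+o(t)}$. So each $h_i$ must lie within $e^{-\nu T+o(t)}$ of a fixed $\Dd$-line. This has probability at most $e^{-2\beta\nu(\nu-1)T+o(t)}$.

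Summing over $X$ gives $\delta^{2\beta}e^{2\kappa T+o(t)}$. Since $T\leq(1+J\eps+D)t$, we can choose $\kappa$ so that $2\kappa T\leq u/1000$. Markov's inequality now gives the second condition in (\ref{good}) with probability $1-o(1)$.

\paragraph{A function that is large on $\mathcal G$}
Fix $i$, $\sigma$ and the corresponding $\tau$. Let $\xi_0$ and $\xi$ belong to the set in the lemma, with $A_i\xi_0$ and $A_i\xi$ in the same cube of side $e^{-\sigma}$. It suffices to show that, for fixed $\xi_0$, all such $\xi$ lie in $O(e^{(N_i-1/7)u})$ cubes of side $e^{-\sigma-u}$.

Put $\Theta=e^{u/4}$ and $y_k=a_\tau k\exp(\xi_0)y$. For $\zeta\in E_i$, let $\pi_k\zeta$ be the orthogonal projection of $k\zeta$ to $E_i^+$. Let $\zeta$ be any point of $E_i$ within $e^{-3u/4}$ of $e^{\lambda\tau}\Pi_i(\xi-\xi_0)$. Then $|\zeta|=O(\Theta)$ and
\[
\exp(\xi)\exp(-\xi_0)=1+e^{-\lambda\tau}\zeta+O(e^{-\sigma-u}).
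\]
Conjugating by $a_\tau k$ gives $1+\pi_k\zeta+O(e^{-3u/4})$, and so
\begin{equation}\label{shear}
a_\tau k\exp(\xi)y=(1+O(e^{-u/2}))(1+\pi_k\zeta)y_k.
\end{equation}

We must also account for the factor $h$. Write $kh=pk'$ by the Iwasawa decomposition, with $p$ lower triangular. Then $a_\tau pa_{-\tau}$ is an element of $S$ of the form $1+O(e^{-w})$. The map $k\mapsto k'$ is a diffeomorphism of $K$ which is $C^1$-close to the identity.

For $\theta\in E_i^+$, let $F_k(\theta)$ be the indicator of $(1+\theta)y_k\in\mathcal S_1$. From (\ref{good}) and (\ref{shear}) we conclude that
\begin{equation}\label{small}
\int_{K_1}F_k(\pi_k\zeta)\,dk\leq2\delta^{3\beta/2},
\end{equation}
and that $(1+\pi_k\zeta)y_k$ is $1/(2R)$-thick for all $k$ outside a set of measure $o(1)$.

Let $\bar F_k(\theta)$ be the average of $F_k(\theta+\theta')$ over $\theta'$ in the unit ball of $E_i^+$. If $(1+\theta)y_k$ is $1/(2R)$-thick, it contains a matrix $X$ within $R_1/R$ of $R_1P_0$. Some value of the $(1,1)$ entry, of size $O(R_1/R)$, would make $X$ singular. The map $1+\theta'$ changes only this entry, by $\ell(X')$. As a function of $\theta'$, this change is an orthogonal projection onto $\Dd$ times a factor comparable to $R_1$. Hence a proportion $\gtrsim(\delta/R_1)^\beta$ of the $\theta'$ bring the entry within $\delta$ of that value. Together with (\ref{small}), this gives
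\begin{equation}\label{large}
\Gamma(\zeta):=\int_{K_1}(\bar F_k-F_k)(\pi_k\zeta)\,dk\geq\delta^\beta e^{-o(t)}.
\end{equation}

\paragraph{The function is small on average}
The function $\Gamma$ is defined on all of $E_i$ and does not depend on $\xi$. Let $\varphi$ be the Gaussian density on $E_i$ with covariance $\Theta^2\cdot1$. We estimate $\int\Gamma^2\varphi$ by expanding the square.

Given $k,l\in K$, let $\vartheta$ be the angle between the $\Dd$-lines spanned by the first rows of their first components. Then $\Pp\{\vartheta\leq x\}\leq Cx$. The maps in $k^{-1}E_i^+$ take values in $k^{-1}(\Dd e_{11})$, so the spaces $k^{-1}E_i^+$ and $l^{-1}E_i^+$ make an angle of at least $\vartheta$. For $|\theta'|\leq1$ we can therefore find $\zeta'\in E_i$ with
\[
\pi_k\zeta'=\theta',\qquad\pi_l\zeta'=0,\qquad|\zeta'|\leq1/\sin\vartheta.
\]
Translation by $\zeta'$ leaves functions of $\pi_l\zeta$ unchanged, and changes $\varphi$ by $O(|\zeta'|/\Theta)$ in $L^1$. Averaging over $\theta'$, we get
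\[
\Big|\int(\bar F_k-F_k)(\pi_k\zeta)\,(\bar F_l-F_l)(\pi_l\zeta)\,\varphi(\zeta)\,d\zeta\Big|
\leq C\min\Big(1,\frac1{\Theta\sin\vartheta}\Big).
\]
Thus $\int\Gamma^2\varphi\leq C\Theta^{-1}\log\Theta$. The points $\zeta=O(\Theta)$ satisfying (\ref{large}) therefore have volume at most
\[
\Theta^{N_i-1}\delta^{-2\beta}e^{o(t)}\leq\Theta^{N_i}e^{-u/7}.
\]
Each admissible $\xi$ supplies a ball of radius $e^{-3u/4}$ of such points. This gives the required covering bound. \hspace*{\fill}~\IEEEQED

\subsection{Proof of Lemma \ref{growth}}
For an invertible linear map $A$ of $E$, consider the channel $Z=A\xi+Z_0$, with $Z_0$ standard Gaussian. Let $\mathcal I(A)$ be its mutual information, and put
\[
\Sigma=\mathrm{Cov}(A\xi\mid Z),\qquad\bar\Sigma=\Ee\,\Sigma.
\]
Then $0\leq\bar\Sigma\leq1$. The unit cube containing $A\xi$ has entropy $O(1)$ given $Z$, and given that cube the mutual information is $O(1)$. Hence
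\begin{equation}\label{compare}
\mathcal I(e^\sigma A)=\Ent_\sigma(A\xi)+O(1).
\end{equation}
We use the I-MMSE formula and its derivative \cite{GSV,PP} in the following form. If $g^Tg=1+P$, then
\begin{equation}\label{hess}
\mathcal I(gA)=\mathcal I(A)+\tfrac12\tr(P\bar\Sigma)-\tfrac14\Ee\tr(P\Sigma P\Sigma)+o(\norm P^2).
\end{equation}
Along the family $e^\sigma A$ we have $\partial_\sigma\mathcal I=\tr\bar\Sigma$ and $\partial_\sigma\bar\Sigma=2\Ee(\Sigma-\Sigma^2)$.

Fix $i$ and take $A=e^\sigma a_skA_i$. Let $\mathcal Z$ be the span of the projections $\Pi_l$, and put
\[
\Phi(\sigma,s,k)=\Ee\dist(\Sigma,\mathcal Z)^2.
\]

\setcounter{paragraph}{0}
\paragraph{Small gain makes $\Sigma$ commute with $S'$}
For symmetric $P$ define
\[
\mathcal Q(P)=\tr(P^2\bar\Sigma)-\Ee\tr(P\Sigma P\Sigma)
=\tfrac12\Ee\norm{[P,\Sigma]}^2+\tfrac12\partial_\sigma\tr(P^2\bar\Sigma).
\]
For any linear map $T$, formula (\ref{hess}) gives
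\begin{equation}\label{second}
2\,\partial_\theta^2\,\mathcal I(e^{\theta T}A)\big|_{\theta=0}=\mathcal Q(T+T^T)+\tr([T^T,T]\bar\Sigma).
\end{equation}
Let $\Lambda$ be the generator of $a_s$ on $E$. Then $\partial_s\mathcal I=\tr(\Lambda\bar\Sigma)=O(1)$ and $\partial_s^2\mathcal I=2\mathcal Q(\Lambda)$. Therefore
\begin{equation}\label{radial}
\int_0^w\mathcal Q(\Lambda)\,ds=O(1).
\end{equation}

Let $U$ run through the actions on $E$ of the elements $qe_{1j}$ of either factor of the Lie algebra of $S'$, where $j\geq2$ and $q$ is in the standard basis of $\Dd$. Then $a_sUa_{-s}=e^{\nu s}U$ and $\sum_U[U,U^T]=\beta\Lambda$, and $U-U^T$ is tangent to $K$.

Take $T=a_s(U-U^T)a_{-s}=e^{\nu s}U-e^{-\nu s}U^T$. By invariance of Haar measure, the average of (\ref{second}) over $k$ is zero. We have
\[
T+T^T=2\sinh(\nu s)(U+U^T),\qquad[T^T,T]=-2\sinh(2\nu s)[U,U^T].
\]
Summing over $U$, we find
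\begin{equation}\label{drift}
\beta\,\partial_s\Ee_k\mathcal I=\tanh(\nu s)\sum_U\Ee_k\mathcal Q(U+U^T).
\end{equation}

A symmetric map commuting with $\Lambda$ and all $U+U^T$ commutes with all $U$ and $U^T$, and hence with $S'$. It lies in $\mathcal Z$, because the $E_l$ are irreducible and not isomorphic. So $\dist(\Sigma,\mathcal Z)^2$ is at most a constant times the sum of the squared norms of these commutators.

Integrate (\ref{drift}) over $0\leq s\leq w$, add (\ref{radial}), and average over $\sigma$ and $k$. The terms with $\partial_\sigma$ contribute $O(w/|I|)=O(1)$. Using (\ref{compare}), we obtain
\begin{equation}\label{gain}
c\int_1^w\Ee_\sigma\Ee_k\Phi\,ds\leq\Delta_i(\xi)+C.
\end{equation}
This proves the first assertion.

For the second we may assume $\eta\leq1$. By (\ref{gain}) we can fix $k$ and $s_1\in[1,v]$ such that
\begin{equation}\label{choice}
\Ee_\sigma\Phi(\sigma,s_1,k)\leq C\eta,\qquad\frac1w\int_1^w\Ee_\sigma\Phi(\sigma,s,k)\,ds\leq C\eta.
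\end{equation}
Write $Z_\sigma$ and $\Sigma_\sigma$ for the observation and the covariance at $(\sigma,s_1,k)$.

\paragraph{The covariance is almost a projection}
Let $f$ be the logarithm of the density of $Z$, so that $\Sigma=1+\nabla^2f(Z)$. The derivatives of $f$ at $Z$ are polynomials in conditional moments of $Z_0$. Their moments are therefore bounded independently of the law of $\xi$. Use coordinates adapted to the $E_l$. If $\psi$ is a fixed linear function of $\Sigma$ vanishing on $\mathcal Z$, integration by parts gives
\[
\Ee|\partial_a\psi|^2=-\Ee\big[\psi(\partial_a^2\psi+\partial_a\psi\,\partial_af)\big]\leq C\Phi^{1/2}.
\]
There are no boundary terms, since $\xi$ is bounded. For indices $b\neq a$ in the same block, symmetry of third derivatives gives
\[
\partial_a\Sigma_{aa}=\partial_a(\Sigma_{aa}-\Sigma_{bb})+\partial_b\Sigma_{ab}.
\]
Hence $\Ee|\partial_a\Sigma_{aa}|^2\leq C\Phi^{1/2}$. Put $\psi_+=\max(\Sigma_{aa}-1,0)$. A second integration by parts gives
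\[
\Ee\psi_+^2=\Ee[\psi_+\partial_a^2f]=-\Ee[\partial_a\psi_+\,\partial_af]-\Ee[\psi_+(\partial_af)^2]\leq C\Phi^{1/4}.
\]
For $x\geq0$ we have $\dist(x,\{0,1\})^2\leq x-x^2+2x\max(x-1,0)$. Therefore
\[
\sum_a\Ee\dist(\Sigma_{aa},\{0,1\})^2\leq\tfrac12\partial_\sigma\tr\bar\Sigma+C\Phi^{1/8}.
\]
Let $\mathcal Z_0$ be the finite set of projections in $\mathcal Z$, including $0$. Averaging over $\sigma$ and using (\ref{choice}), we get
\begin{equation}\label{proj}
\Ee_\sigma\Ee\dist(\Sigma_\sigma,\mathcal Z_0)\leq C\eta^{1/16}.
\end{equation}

\paragraph{Its trace does not increase with the scale}
From now on $\sigma$ is averaged over $[5\lambda w,2Dt-w]$. For $0\leq s\leq w/(2\lambda)$, let $Z'$ and $\Sigma'$ belong to the parameters $(\sigma+\lambda s,s_1+s,k)$. Both $e^{\lambda s}a_s$ and $e^{\lambda s}a_{-s}$ are at least $1$. We may thus couple the observations as a chain of degraded Gaussian channels
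\[
\xi\to Z_{\sigma+2\lambda s}\to Z'\to Z_\sigma.
\]
In each $E_l$ choose unit vectors $e^-$ and $e^+$ of weights $-\lambda$ and $\lambda$. The $e^-$-coordinate of the signal is the same in $Z'$ and $Z_\sigma$. The $e^+$-coordinate is the same in $Z_{\sigma+2\lambda s}$ and $Z'$. The law of total variance gives
\[
\Ee[\langle\Sigma'e^-,e^-\rangle\mid Z_\sigma]\leq\langle\Sigma_\sigma e^-,e^-\rangle,\qquad
\Ee[\langle\Sigma_{\sigma+2\lambda s}e^+,e^+\rangle\mid Z']\leq\langle\Sigma'e^+,e^+\rangle.
\]
By (\ref{choice}), all three covariances are scalar on $E_l$, up to an error of mean $O(\eta^{1/2})$ when $\sigma$ and $s$ are averaged. Combine the two inequalities and sum over $l$. With
\[
\Psi_\sigma=\frac1w\int_\sigma^{\sigma+w}\Ee[\tr\Sigma_{\sigma'}\mid Z_\sigma]\,d\sigma',
\]
the result is
\begin{equation}\label{decrease}
\Ee_\sigma\Ee\max(\Psi_\sigma-\tr\Sigma_\sigma,0)\leq C\eta^{1/2}.
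\end{equation}

\paragraph{Regularity identifies the projection}
Put $\bar\sigma=u\lfloor\sigma/u\rfloor$ and
\[
\alpha(\sigma)=\big(\Ent_{\bar\sigma+w}(\xi)-\Ent_{\bar\sigma}(\xi)\big)/w.
\]
By the I-MMSE formula for the posterior law, $w\Psi_\sigma$ is the mutual information of $\xi$ and $Z_{\sigma+w}$ given the value of $Z_\sigma$. Let $Q,Q'$ be the cubes of sides $e^{-\sigma},e^{-\sigma-w}$ containing $\xi$. For any event $\mathcal A$ determined by $Z_\sigma$, the chain rule gives
\[
\Ee[w\Psi_\sigma\mid\mathcal A]\geq\Ent(Q'\mid\mathcal A)-\Ent(Q\mid\mathcal A)
-\mathsf I(\xi;Z_\sigma\mid Q,\mathcal A)-\Ent(Q'\mid Z_{\sigma+w},\mathcal A),
\]
where $\mathsf I$ denotes mutual information. By regularity, the first difference is at least $w\alpha(\sigma)-Cu+\log\Pp(\mathcal A)$. After multiplication by $\Pp(\mathcal A)$, the last two terms are at most $\mathsf I(\xi;Z_\sigma\mid Q)$ and $\Ent(Q'\mid Z_{\sigma+w})$. Both are $O(u)$, since $a_{s_1}kA_i$ and its inverse have norm $e^{O(u)}$.

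Taking $\mathcal A=\{\Psi_\sigma<\alpha(\sigma)\}$ gives $\Ee\max(\alpha(\sigma)-\Psi_\sigma,0)\leq C\eps$. With (\ref{decrease}), we get
\[
\Ee_\sigma\Ee\max(\alpha(\sigma)-\tr\Sigma_\sigma,0)\leq C\eta^{1/2}.
\]
The averages of $\alpha(\sigma)$ and of $\tr\bar\Sigma_\sigma=\partial_\sigma\mathcal I$ are both $\Ent_{2Dt}(\xi)/|I|+O(\eps)$. It follows that $\Ee_\sigma\Ee|\alpha(\sigma)-\tr\Sigma_\sigma|\leq C\eta^{1/2}$.

The elements of $\mathcal Z_0$ have distinct traces. Let $\Pi(\sigma)$ be the one whose trace is nearest to $\alpha(\sigma)$, taking the smaller in case of a tie. It is deterministic, depends only on $\bar\sigma$, and is the same for every $i$. By (\ref{proj}),
\begin{equation}\label{phase}
\Ee_\sigma\Ee\norm{\Sigma_\sigma-\Pi(\sigma)}\leq C\eta^{1/16}.
\end{equation}

\paragraph{Porosity makes the projection vanish}
Let $\sigma\in u\Z$. For $\sigma\leq\sigma'\leq\sigma+u$, consider the channel with matrix
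\[
a_{s_1}k\big(e^{\sigma'}\Pi_i+e^{\sigma+u}(1-\Pi_i)\big).
\]
It is a degraded version of $Z_{\sigma'}$, with the same signal in $E_i$. The derivative of its mutual information in $\sigma'$ is therefore at least $\tr(\Pi_i\bar\Sigma_{\sigma'})$. By (\ref{compare}), (\ref{porous}) and $s_1\leq v$,
\[
\int_\sigma^{\sigma+u}\tr(\Pi_i\bar\Sigma_{\sigma'})\,d\sigma'
\leq\Ent_{\sigma+u}(\xi)-\Ent_\sigma(A_i\xi)+Cv\leq(N_i-1/9)u.
\]
If $\Pi(\sigma)\geq\Pi_i$, the integrand in (\ref{phase}) thus has average at least $c$ on this interval. Such intervals form a proportion $O(\eta^{1/16})$ of all intervals.

This holds for every $i$, so $\Pi(\sigma)=0$ outside a proportion $O(\eta^{1/16})$ of the scales. By (\ref{phase}) again, $\Ee_\sigma\tr\bar\Sigma_\sigma\leq C\eta^{1/16}$. This average is $\Ent_{2Dt}(\xi)/|I|+O(\eps)$, which proves the lemma. \hspace*{\fill}~\IEEEQED

\begin{thebibliography}{99}
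\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, ``Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus'', \emph{J. Amer. Math. Soc.}, vol. 24, 2011.
\bibitem{Eldan} R. Eldan, ``Thin shell implies spectral gap up to polylog via a stochastic localization scheme'', \emph{Geom. Funct. Anal.}, vol. 23, 2013.
\bibitem{EKPKL} P. Elia, K. R. Kumar, S. A. Pawar, P. V. Kumar and H.-F. Lu, ``Explicit space-time codes achieving the diversity-multiplexing gain tradeoff'', \emph{IEEE Trans. Inf. Theory}, vol. 52, 2006.
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels'', \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.
\bibitem{Herstein} I. N. Herstein, ``Jordan homomorphisms'', \emph{Trans. Amer. Math. Soc.}, vol. 81, 1956.
\bibitem{HS} M. Hochman and P. Shmerkin, ``Local entropy averages and projections of fractal measures'', \emph{Ann. of Math.}, vol. 175, 2012.
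\bibitem{KO} W. Kim and H. Oh, ``Determinant values on lattices'', arXiv:2607.18038, 2026.
\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, ``Flows on homogeneous spaces and Diophantine approximation on manifolds'', \emph{Ann. of Math.}, vol. 148, 1998.
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The Book of Involutions}, Amer. Math. Soc., 1998.
\bibitem{Lin} Z. Lin, ``Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups'', arXiv:2511.15696, 2025.
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, ``Effective equidistribution for some one parameter unipotent flows'', \emph{Ann. of Math.}, vol. 204, 2026.
\bibitem{LVG} L. Luzzi, R. Vehkalahti and A. Gorodnik, ``Towards a complete DMT classification of division algebra codes'', \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2016.
\bibitem{Margulis} G. A. Margulis, ``Discrete subgroups and ergodic theory'', in \emph{Number Theory, Trace Formulas and Discrete Groups}, Academic Press, 1989.
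\bibitem{PP} M. Payar\'o and D. P. Palomar, ``Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels'', \emph{IEEE Trans. Inf. Theory}, vol. 55, 2009.
\bibitem{PU} S. Pumpl\"un and T. Unger, ``Space-time block codes from nonassociative division algebras'', arXiv:1006.2348.
\bibitem{Ratner} M. Ratner, ``Raghunathan's topological conjecture and distributions of unipotent flows'', \emph{Duke Math. J.}, vol. 63, 1991.
\bibitem{SRS} B. A. Sethuraman, B. S. Rajan and V. Shashidhar, ``Full-diversity, high-rate space-time block codes from division algebras'', \emph{IEEE Trans. Inf. Theory}, vol. 49, 2003.
\bibitem{TV} S. Tavildar and P. Viswanath, ``Approximately universal codes over slow-fading channels'', \emph{IEEE Trans. Inf. Theory}, vol. 52, 2006.
\bibitem{VLL2013} R. Vehkalahti, H.-F. Lu and L. Luzzi, ``Inverse determinant sums and connections between fading channel information theory and algebra'', \emph{IEEE Trans. Inf. Theory}, vol. 59, 2013.
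\bibitem{VL} R. Vehkalahti and L. Luzzi, ``The DMT of real and quaternionic lattice codes and DMT classification of division algebra codes'', arXiv:2102.09910, 2021.
\bibitem{ZT} L. Zheng and D. Tse, ``Diversity and multiplexing: a fundamental tradeoff in multiple-antenna channels'', \emph{IEEE Trans. Inf. Theory}, vol. 49, 2003.
\end{thebibliography}

\end{document}
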